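\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Alt}{\mathrm{Alt}}

\title{No universal automorphism group for shifts of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that no irreducible shift of finite type has an automorphism group containing the automorphism groups of all mixing shifts of finite type. More precisely, for each $q$ we construct a finitely generated group of automorphisms of a mixing shift of finite type which does not act faithfully by automorphisms on the edge shift of any strongly connected graph with fewer than $\sqrt q$ vertices. It follows that these automorphism groups fall into infinitely many classes under mutual embeddability. Neither irreducible sofic shifts nor stabilized automorphism groups provide a universal group.
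\end{abstract}

\section{Introduction}

The \emph{automorphism group} $\Aut(X)$ of a subshift $X \subset \Sigma^\Z$ consists of the homeomorphisms of $X$ commuting with the shift $\sigma$. A \emph{shift of finite type} (SFT) is a subshift defined by finitely many forbidden words. Every irreducible SFT is conjugate to the \emph{edge shift} of a strongly connected finite graph, that is, to its space of bi-infinite paths. We refer to \cite{LiMa95} for background.

These groups have been studied since \cite{He69,BoLiRu88}, and there are strong embedding theorems for them. Kim and Roush \cite{KiRo90} embedded the automorphism group of any full shift in that of any infinite irreducible SFT. This was extended to uncountable sofic shifts in \cite{Sa15} and to stabilized automorphism groups in \cite{HaKrSc20}. By \cite{Sa18}, one finitely generated group of automorphisms of a full shift contains copies of all finitely generated automorphism groups of full shifts.

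In all of these theorems the group being embedded comes from a full shift. Salo \cite[Question~1]{Sa15} asked when $\Aut(X)$ embeds in $\Aut(Y)$ for two mixing SFTs, and the same is asked for strongly irreducible subshifts on groups in \cite[Question~7.3]{BaCaRi25}. The obstructions of \cite{Sa25} separate full shifts over different groups, so they do not apply here. The first thing to decide is whether this preorder has a greatest element: is there a mixing SFT whose automorphism group contains all the others?

We show that there is not. The abstract subgroups of $\Aut(Y)$ give a lower bound on the number of vertices needed to present $Y$, and this bound can be arbitrarily large. We do not obtain a full description of the preorder.

Our examples are built on the Widom--Rowlinson shift \cite{WiRo70}, in which two different \emph{spins} out of $q$ may not be adjacent. A long run of spins carries one of $q$ values from one end to the other. We prove that any faithful action of our group on $Y$ must reproduce such runs, over long distances in $Y$. We then count periodic points of $Y$ according to the spins seen at two distant places. Recolouring a run, as in the random-cluster representation \cite{FoKa72}, shows that the resulting $q \times q$ matrix is invertible. Cutting and pasting paths shows that its rank is bounded in terms of the graph.

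To get short words for our automorphisms we use the commutator trick of Barrington \cite{Ba89}, with large fan-in as in \cite{Cl91}. Alternating groups acting under a clopen condition were brought into this subject in \cite{Sa17,Sa18}. We use them to attach a set of points to each finite orbit, much as closed sets are attached to confined subgroups in \cite{Ma18}. Apart from basic facts about edge shifts, the proof of the main theorem is self-contained.

\section{Results and corollaries}

\begin{theorem}
\label{thm:Main}
For every $q \geq 2$ there are a mixing SFT $X_q$ and a finitely generated group $G_q \leq \Aut(X_q)$ with the following property. If $Y$ is the edge shift of a strongly connected graph with $r$ vertices and $G_q$ embeds in $\Aut(Y)$, then $q \leq r^2$.
\end{theorem}

The number of edges plays no role in the bound. Full shifts are the case $r = 1$.

\begin{corollary}
For every irreducible sofic shift $Y$ there is a mixing SFT $X$ such that some finitely generated subgroup of $\Aut(X)$ does not embed in $\Aut(Y)$.
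\end{corollary}

\begin{proof}
By a theorem of Krieger \cite{Kr84}, every automorphism of $Y$ lifts uniquely to the edge shift of its Fischer cover, which is a strongly connected graph. Thus $\Aut(Y)$ embeds in the automorphism group of that edge shift. Take $X = X_q$ with $q$ large.
\end{proof}

\begin{corollary}
There are mixing SFTs $Y_1, Y_2, \ldots$ such that $\Aut(Y_i)$ embeds in $\Aut(Y_j)$ if and only if $i \leq j$.
\end{corollary}

\begin{proof}
Let $Y_1 = X_2$ and $Y_{i+1} = Y_i \times X_q$, where $q$ is so large that $G_q$ does not embed in $\Aut(Y_i)$.
\end{proof}

The \emph{stabilized automorphism group} of $Y$ is $\bigcup_k \Aut(Y, \sigma^k)$, see \cite{HaKrSc20}.

\begin{corollary}
If $Y$ is a mixing edge shift with $r$ vertices and $q > r^2$, then $G_q$ does not embed in the stabilized automorphism group of $Y$.
\end{corollary}

\begin{proof}
A finitely generated subgroup lies in some $\Aut(Y, \sigma^k)$, and $(Y, \sigma^k)$ is the edge shift of a strongly connected graph on the same vertices.
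\end{proof}

\section{The construction}

Take $q$ symbols called \emph{spins} and eight symbols called \emph{free}. A free symbol consists of three bits, its \emph{type}, \emph{marker} and \emph{data}. Let $W$ be the SFT on these symbols in which two different spins are never adjacent, and let
\[ X_q = W \times (\F_2^3)^\Z \times (\F_2^{19})^\Z. \]
This is a mixing SFT. The second factor consists of three binary \emph{register tracks}. The third is the \emph{scratch track}, with bits $d_0, \ldots, d_{18}$. The product of the first two factors is the \emph{base}. A clopen subset $P$ of the base \emph{holds at $i$} in $z$ if $\sigma^i z \in P$.

A \emph{flip} is one of the following involutions, acting on a single cell:
\begin{itemize}
\item change the bit on a given register track;
\item change the data bit, if the symbol is free and has a given type;
\item exchange a given spin $s$ with a given free symbol, if both neighbours are $s$ or free.
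\end{itemize}
Copies of the same flip at different cells commute. Let $G = G_q$ be generated by the following finitely many automorphisms:
\begin{itemize}
\item the shift of the scratch track;
\item the maps applying to each scratch symbol an affine bijection that depends on the base symbol in the same cell;
\item for each flip, the map applying it at all cells where $d_0 = 1$.
\end{itemize}

For a clopen set $P$ in the base and $j \neq k$, let $e_{jk}(P)$ add $d_k$ to $d_j$, and let $\lambda_j(P)$ add $1$ to $d_j$, at every cell where $P$ holds. Call $P$ a \emph{conjunction of width $n$} if it is an intersection of conditions on single cells of $[-n,n]$.

\begin{lemma}
\label{lem:And}
All $e_{jk}(P)$ and $\lambda_j(P)$ are in $G$. If $P$ is a conjunction of width $n$, they have word length $O(n^{3/2})$.
\end{lemma}

\begin{proof}
Conjugating by generators permutes the scratch bits, and conjugating by the scratch shift translates $P$. Split a conjunction $P$ into conjunctions $P_1, \ldots, P_{16}$ on consecutive blocks of cells. Let $A = e_{16,15}(P_{16}) \cdots e_{1,0}(P_1)$. At each cell this is a linear map, and the last of the bits $d_0, \ldots, d_{16}$ in the image of the zeroth basis vector is $1$ exactly when $P$ holds. Writing $1$ for the condition that always holds, we get
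\[ [e_{18,16}(1),\; A\, e_{0,17}(1) A^{-1}] = e_{18,17}(P). \]
Each $P_i$ is used four times. Hence the length $f(n)$ needed for $n$ consecutive cells satisfies $f(16n) \leq 64 f(n) + O(n)$, and $f(n) = O(n^{3/2})$.

The map $\lambda_j(P)$ is the commutator of $e_{jk}(P)$ with $\lambda_k(1)$. Finally, any clopen set is a disjoint union of conjunctions.
\end{proof}

Fix a large integer $\ell$. A \emph{name} is a word of $\ell$ free symbols, all of one type, with marker bits $10\cdots0$. There are $2^\ell$ names of each type, and distinct occurrences of names never overlap. A \emph{gate} is one of the following involutions of $W$, acting trivially on the other tracks.
\begin{itemize}
\item $(h\;p)_C$ exchanges two names $h, p$ of the same type, wherever one of them starts and $C$ holds. Here $C \subset W$ is clopen and does not depend on the data bits of symbols of that type. We write $(h\;p)$ if $C = W$.
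\item $E(h,s,p)$, for names $h, p$ of different types and a spin $s$, exchanges $hs^\ell$ and $hp$ wherever the next symbol is $s$ or free.
\item $F(h,a,s,t)$, for $1 \leq a < \ell$ and spins $s \neq t$, exchanges $hs^a$ and $ht^a$ wherever the next symbol is free.
\end{itemize}
In the last two cases we call $h$ the \emph{anchor}. A rewritten window follows a symbol of the type of $h$ and contains no such symbol. So different windows are neither overlapping nor adjacent, and the rewritings are independent.

The \emph{short} gates are the gates $E$, $F$ and $(h\;p)$, together with those $(h\;p)_C$ where $C$ or its complement says that the name is immediately followed, or immediately preceded, by a given word. This word is a name of the other type or some $s^\ell$. A clopen set is \emph{sparse} if it never holds at two distinct positions at distance less than $\ell$.

\begin{lemma}
\label{lem:Gates}
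\begin{enumerate}
\item[(a)] $G$ contains every gate, also when restricted to the positions where a given clopen condition on the registers holds.
\item[(b)] Short gates have word length $O(\ell^{3/2})$. If $C$ says that the name is followed by $s^n$, where $n \geq \ell$, then $(h\;p)_C$ has word length $O(n^{3/2})$.
\item[(c)] Let $P$ be sparse and independent of register track $k$. Then $G$ contains the map applying any given permutation of $\F_2^\ell$ to track $k$ on $[i,i+\ell)$, for all $i$ where $P$ holds.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a flip $\tau$ and a set $J \subset [0,2\ell]$. Alternate the generator for $\tau$ with scratch shifts. In length $O(\ell)$ this gives the map that, for each $i$ with $d_0 = 1$ at $i$, applies $\tau$ on $i + J$. If $P$ is unaffected by $\tau$, the commutator of this map with $e_{01}(P)$ applies $\tau$ on $i + J$ for those $i$ where $P$ holds and $d_1 = 1$. Call such a map a \emph{layer}.

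Suppose a product of layers with the same $P$ applies an involution $\iota$, independently, to a window at each such $i$. Suppose $Q$ is unaffected by these applications of $\iota$. Then the commutator with $\lambda_1(Q)$ applies $\iota$ exactly where $P$ and $Q$ hold, and leaves the scratch track unchanged. We use this as follows.

For $(h\;p)_C$, let $P$ say that a name of the type of $h$ starts here, and let $\iota$ change the data bits where $h$ and $p$ differ. Let $Q$ say that the name is $h$ or $p$ and that $C$ holds.

For $E$ and $F$, let $P$ say that $h$ starts here and that the window after it contains no symbol of the type of $h$. Let $Q$ say that the window contains one of the two words to be exchanged and that the next symbol is as required. For $E$, let $\iota$ exchange $s$ with the $j$th symbol of $p$ in the $j$th cell of the window, for all $j$. This takes at most four layers. For $F$, fix a free symbol $b$ of the other type and let $\iota = \tau_s \tau_t \tau_s$, where $\tau_s$ applies the flip between $s$ and $b$ throughout the window.

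A condition on the registers can be added to $Q$ in all cases. For the gates in (b), the indicator of $Q$ is a sum of boundedly many indicators of conjunctions, so Lemma~\ref{lem:And} gives the bounds.

For (c) it suffices to obtain transpositions. Let $\iota$ change the bits where the two words differ, and let $Q$ say that the window contains one of them.
\end{proof}

\section{Finite actions}

In this section $G$ acts on a finite set $\Omega$ with $|\Omega| \leq 2^\beta$, where $2\beta < 2^{\ell/2}$. We associate to each $y \in \Omega$ a set of points of $W$ on which the gates act as they do on $y$.

\begin{lemma}
\label{lem:Commuting}
If $\Gamma_1, \ldots, \Gamma_k \leq G$ are pairwise commuting perfect groups and none of them fixes $y$, then $k \leq 2\beta$.
\end{lemma}

\begin{proof}
Let $H$ be the stabilizer of $y$ in $\Gamma_1 \cdots \Gamma_k$. Suppose $\Gamma_i$ is contained in both $H\Gamma_1 \cdots \Gamma_{i-1}$ and $H\Gamma_{i+1} \cdots \Gamma_k$. For $a, b \in \Gamma_i$ there are then $au, bv \in H$ with $u \in \Gamma_1 \cdots \Gamma_{i-1}$ and $v \in \Gamma_{i+1} \cdots \Gamma_k$. So $[a,b] = [au,bv] \in H$, and $\Gamma_i \leq H$, a contradiction.

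Thus one of the two chains of subgroups $(H\Gamma_1 \cdots \Gamma_i)_i$ and $(H\Gamma_i \cdots \Gamma_k)_i$, with $H$ included, has at least $k/2$ strict inclusions. The orbit of $y$ then has at least $2^{k/2}$ points.
\end{proof}

For a sparse $C \subset W$, let $\Lambda^k_C \leq G$ be the group $\Alt(\F_2^\ell)$ acting on register track $k$ as in Lemma~\ref{lem:Gates}(c). Say $C$ is \emph{void} if $\Lambda^1_C$ fixes $y$. Let $T(y)$ be the set of points of $W$ that contain a name and lie in no void set. A name is \emph{present} in $y$ if it occurs in a point of $T(y)$, and \emph{absent} otherwise.

\begin{lemma}
\label{lem:Support}
The set $T(y)$ is shift-invariant, and the following hold.
\begin{enumerate}
\item[(a)] $T(gy) = gT(y)$ for every gate $g$.
\item[(b)] A gate fixing $T(y)$ pointwise fixes $y$.
\item[(c)] At most $4\beta/\ell$ names are present.
\end{enumerate}
\end{lemma}

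\begin{proof}
Let $C$ be void, let $C' \subset C$ be clopen and let $j \in \Z$. For $\delta \in \F_2^\ell$, let $\Gamma_\delta$ act like $\Lambda^2_{\sigma^j C'}$, but only for those occurrences of $C'$ at which track $1$ reads $\delta$. These $2^\ell$ groups commute, and they are conjugate under $\Lambda^1_C$, which fixes $y$. By Lemma~\ref{lem:Commuting} they all fix $y$, and hence so does $\Lambda^2_{\sigma^j C'}$. Repeating the argument with the two tracks interchanged shows that $\sigma^j C'$ is void.

In particular $T(y)$ is shift-invariant. It also follows that a sparse set covered by void sets is void: by compactness it is a finite disjoint union of void sets $C_i$, and its group lies in the product of the $\Lambda^1_{C_i}$.

For (a), we have $g\Lambda^1_C g^{-1} = \Lambda^1_{gC}$, and gates preserve the property of containing a name.

For (b), let $C$ be the set of points where the gate $g$ performs an exchange at the name starting at the origin (the anchor, for $E$ and $F$). It is sparse and disjoint from $T(y)$, hence void. Write $g = \prod_\delta g_\delta$, where $g_\delta$ acts only at positions where track $1$ reads $\delta$. At such a position there are eight states, given by which of the two exchanged words occurs and by two bits of track $3$. By Lemma~\ref{lem:Gates}, $G$ contains the group $\Gamma_\delta \cong A_8$ permuting these states, and $g_\delta \in \Gamma_\delta$. As before, all $\Gamma_\delta$ fix $y$.

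For (c), the cylinder of a present name is not void, and the corresponding groups commute. So the number $k$ of present names of a given type is at most $2\beta < 2^{\ell/2}$. By (a), every $k$-set of names of that type arises from a point in the orbit of $y$. Therefore $2^\beta \geq \binom{2^\ell}{k} \geq 2^{k\ell/2}$.
\end{proof}

A \emph{renaming} is a type-preserving permutation $\pi$ of the names, viewed as a product of gates $(h\;p)$. By (b), $\pi y$ depends only on the restriction of $\pi$ to the present names. If $p$ is absent, then $(h\;p)_C$ moves $y$ if and only if $h$ occurs in a point of $T(y)$ at a position where $C$ holds. We never use more than $O(2^{\ell/2})$ names at a time, so we can always choose new absent ones.

\section{Locating names}

From now on, $Y$ is as in Theorem~\ref{thm:Main} and $G$ is embedded in $\Aut(Y)$. Implied constants may depend on this embedding. By Lemma~\ref{lem:Gates}, all short gates have radius at most some $R = \Theta(\ell^{3/2})$ on $Y$.

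Let $L \leq 2^{\ell/3}$ be a multiple of the period of the graph, to be chosen later. A \emph{configuration} is a closed path of length $L$, with \emph{sites} indexed by $\Z/L\Z$. For large $\ell$, the previous section applies to the closed paths of any given length at most $L$. A path of length $n$ extends to a closed path of length $n + O(1)$, and also to a configuration if $L - n$ exceeds a constant.

Write $A^{+x}$ for the set of sites within distance $x$ of $A$. We use the following observation repeatedly. If a short gate $g$ fixes $y'$, and $y$ differs from $y'$ only on $A$, then $gy$ differs from $y$ only on $A^{+R}$.

For $h$ present and $p$ absent of the same type, let $\Delta(h,p,y)$ be the nonempty set of sites where $y$ and $(h\;p)y$ differ. The \emph{location} of $h$ is
\[ Z(h,y) = \bigcup_{\pi,p} \Delta(\pi h, p, \pi y), \]
where $\pi$ ranges over renamings and $p$ over names absent from $\pi y$. Absent names have empty location. Clearly $Z(\pi h, \pi y) = Z(h,y)$.

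\begin{lemma}
\label{lem:Local}
There are $\kappa = O(1)$ and $4R \leq \rho = \ell^{O(1)}$, independent of $L$, with the following properties.
\begin{enumerate}
\item[(a)] At most $\kappa(D+\rho)/\ell$ names have locations meeting a given interval of length $D \leq L/2$.
\item[(b)] The symbol $(\pi y)_i$ depends only on the values of $\pi$ at the names whose location in $y$ contains $i$.
\item[(c)] If $y$ and $y'$ agree within distance $\rho$ of $i$, then $i \in Z(h,y)$ if and only if $i \in Z(h,y')$.
\item[(d)] If the definition of a short gate $g$ does not mention $h$, then $Z(h,gy) \subset Z(h,y)^{+\rho}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p, p'$ are absent, then $(p\;p')$ fixes $y$ and $(h\;p')y = (p\;p')(h\;p)y$. Hence
\begin{equation}
\label{eq:Change}
\Delta(h,p',y) \subset \Delta(h,p,y)^{+R}.
\end{equation}
Say $h$ is \emph{active} on an interval $J$ if some $\Delta(h,p,y)$ meets $J$. Close up the restriction of $y$ to $J^{+2R}$ to a periodic point $y'$. If $h$ is absent from $y'$ and $p$ is absent from both, then $\Delta(h,p,y)$ misses $J^{+R}$, so $h$ is not active on $J$ by \eqref{eq:Change}. By Lemma~\ref{lem:Support}(c), $O((|J|+R)/\ell)$ names are active on $J$. Let $c_0 = O(\sqrt\ell)$ be this bound for a single site.

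We claim that for every absent $p$,
\begin{equation}
\label{eq:Stable}
Z(h,y) \subset \Delta(h,p,y)^{+\rho_0}, \qquad \rho_0 = (4c_0+4)R.
\end{equation}
Take two renamings $\pi, \pi'$ sending the present names to disjoint sets, neither containing $p$. For a set $A$ of present names, let $\pi_A$ agree with $\pi'$ on $A$ and with $\pi$ on the other present names. Put $\Delta_A = \Delta(\pi_A h, p, \pi_A y)$. Adding a name to $A$ or removing one moves $\Delta_A$ by at most $R$ in Hausdorff distance.

Given $i \in \Delta(\pi' h, p, \pi' y)$, choose $A$ minimal with $i \in \Delta_A$. Removing any $v \neq h$ from $A$ changes site $i$ in $\pi_A y$ or in $(\pi_A h\;p)\pi_A y$. So $\pi' v$ is active at $i$ in one of these two configurations. Thus $|A| \leq 2c_0+1$, and $i$ is within $(2c_0+1)R$ of $\Delta_\emptyset$. To compare an arbitrary renaming with the identity, apply this twice, through a renaming with new values, and use \eqref{eq:Change} at both ends. This proves \eqref{eq:Stable}, and (a) follows.

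For (d), choose $p$ absent and not mentioned by $g$. Then $g$ commutes with $(h\;p)$, so $\Delta(h,p,gy) \subset \Delta(h,p,y)^{+R}$. Now apply \eqref{eq:Stable}.

For (b), consider two renamings that agree on the names in question. We can pass from one to the other by changing the value at one other name at a time, always to an unused value. By the definition of $Z$, no step changes site $i$.

For (c), let $\pi, p$ witness $i \in Z(h,y)$, and let $J = \{i\}^{+2R}$. By the count just proved, $\ell^{O(1)}$ names have locations meeting $J$. There is a product $\pi_1$ of $\ell^{O(1)}$ transpositions which agrees with $\pi$ on these names, $h$ included, and such that $p$ is absent from $\pi_1 y$. By (b), $\pi_1 y = \pi y$ on $J$. For a suitable $\rho = \ell^{O(1)}$, also $\pi_1 y' = \pi_1 y$ on $J$.

Choose $p'$ absent from both $\pi_1 y$ and $\pi_1 y'$. Since $(p\;p')$ fixes $\pi_1 y$, the configuration $y'' = (p\;p')\pi_1 y'$ agrees with $\pi y$ on $\{i\}^{+R}$. The name $p$ is absent from $y''$, and $(\pi h\;p)$ changes $y''$ at $i$. So $i \in Z(h,y')$.
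\end{proof}

Let $h$ be present, and let $v$ be a name of the other type or a word $s^\ell$. Say $h$ is \emph{bound to $v$ on the right} if every occurrence of $h$ in a point of $T(y)$ is immediately followed by $v$. Binding on the left is defined symmetrically.

\begin{lemma}
\label{lem:Bound}
\begin{enumerate}
\item[(a)] A gate with anchor $h$, or a short gate $(h\;p)_C$ with $p$ absent, changes $y$ only on $Z(h,y)^{+R}$.
\item[(b)] If $h$ is bound to a name $v$, then $Z(h,y) \subset Z(v,y)^{+R}$.
\item[(c)] Suppose $h$ is bound to $v$ in $y$, $h$ is present in $y'$, and $y' = y$ on $Z(h,y')^{+2R}$. Then $h$ is bound to $v$ in $y'$, on the same side.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), the gate fixes $(h\;p')y$ for a new absent name $p'$, by Lemma~\ref{lem:Support}(b).

Let $C$ say that $v$ is adjacent on the relevant side, and let $p$ be absent. For (b), we have $(h\;p)y = (h\;p)_C\, y$, and $(h\;p)_C$ fixes $(v\;p')y$ for a new absent $p'$. So $\Delta(h,p,y) \subset Z(v,y)^{+R}$. The same holds after any renaming.

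For (c), take $p$ absent from both configurations. The gate $(h\;p)_{W \setminus C}$ fixes $y$. By (a) it can change $y'$ only on $Z(h,y')^{+R}$, where it acts as it does on $y$. So it fixes $y'$.
\end{proof}

\section{Threads}

A \emph{chain} is a sequence of distinct present names, each bound to the next, all on the same side. A \emph{thread} is a chain $h_1, \ldots, h_n$ together with sites $z_j \in Z(h_j,y)$ such that consecutive sites are at distance at most $R$. By Lemma~\ref{lem:Bound}(b), any chain and any $z_1 \in Z(h_1,y)$ extend to a thread.

A thread \emph{crosses} an interval if its sites lie in the interval and its first and last sites are within $R$ of opposite ends. It then has subthreads crossing all subintervals of length at least $4R$. Threads are \emph{disjoint} if they have no names in common. Lemma~\ref{lem:Local}(a) gives the following, for $\rho \leq D$ and $x + D \leq L/4$.
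\begin{quote}
$(*)$ A thread that starts within $x$ of $z$ and has more than $\kappa(2x+2D+\rho)/\ell$ names has a subthread crossing $[z+x, z+x+D]$ or $[z-x-D, z-x]$.
\end{quote}

Let $K(D)$ be the largest number of disjoint threads crossing one interval of length $D$, over all configurations. It is nonincreasing in $D$. A crossing thread has at least $D/2R$ names, so for $\rho \leq D \leq L/2$ we have
\[ K(D) \leq 4\kappa R/\ell = O(\sqrt\ell). \]
This bound is the reason we needed an exponent less than $2$ in Lemma~\ref{lem:And}.

\begin{lemma}
\label{lem:Plateau}
For every sufficiently large constant $c$ and all large $\ell$, we can choose $L$ and $D \geq \rho$ so that $D' = \ell^c D$ satisfies $(D')^2 \leq L$ and $K(D) = K(D') \geq 1$.
\end{lemma}

\begin{proof}
Let $m = \lceil 4\kappa R/\ell \rceil + 1$ and $D_j = \ell^{cj}$ for $1 \leq j \leq m$. Choose $L$ between $D_m^2$ and $2D_m^2$. Then $L = \ell^{O(\sqrt\ell)} \leq 2^{\ell/3}$ for large $\ell$. By the pigeonhole principle, it suffices to show that $K(D_m) \geq 1$.

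Choose $n = O(D_m)$ large enough for $(*)$ with $x = 0$ and $D = D_m$. Let $C$ say that a name is followed by $s^{n\ell}$. The gate $(h\;p)_C$ is nontrivial and has radius $O((n\ell)^{3/2}) = o(L)$ on $Y$. Since the action is faithful, it moves some configuration $y$. So $h_0 s^{n\ell}$ occurs in a point of $T(y)$ for some $h_0 \in \{h,p\}$.

Take absent names $h_1, \ldots, h_n$ of alternating types and apply $E(h_{j-1},s,h_j)$ for $j = 1, \ldots, n$. In the result, $h_n, \ldots, h_1$ is a chain, and $(*)$ applies.
\end{proof}

Fix these choices and write $K = K(D)$. A quantity is \emph{small} if it is at most $\ell^{O(1)} D$, with an exponent independent of $c$. Only finitely many such exponents occur below, and we take $c$ larger than all of them. Thus small quantities are $o(D')$.

The maximality of $K$ forces a maximal family of threads to be well behaved.

\begin{lemma}
\label{lem:Clean}
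There are a small $\theta$ and a configuration $y_0$ with $K$ disjoint threads crossing $[D'/3, 2D'/3]$, such that
\begin{itemize}
\item the location of each name on these threads lies within $\theta$ of its site, and
\item consecutive names on them are bound to each other in both directions.
\end{itemize}
\end{lemma}

\begin{proof}
Take $y$ with $K$ disjoint threads crossing $[0,D']$. Let $n_0$ be small and large enough for $(*)$ with $x = 0$, and let $\theta = D + n_0 R$.

Suppose a name $h$ on one of the threads has site $z$, that $z' \in Z(h,y)$, and that $z, z' \in [D'/10, 9D'/10]$. We claim $|z - z'| \leq \theta$. The $n_0$ names of the thread starting from $h$ also form a thread starting at $z'$. Part of it crosses an interval $J$ of length $D$ with endpoint $z'$. If $|z - z'| > \theta$, the original sites of these names are outside $J$. The $K$ original threads then supply $K$ more disjoint threads crossing $J$, which is impossible.

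Now take subthreads crossing $[D'/4, 3D'/4]$, and let $\pi$ exchange their names with absent ones. By the claim and Lemma~\ref{lem:Local}(b), $\pi y = y$ within $3\rho$ of the endpoints of $I = [D'/5, 4D'/5]$. Let $y_0$ equal $\pi y$ on $I$ and $y$ elsewhere. By Lemma~\ref{lem:Local}(c), $Z(\pi h, y_0) = Z(h,y) \cap I$ for each of these names $h$. By Lemma~\ref{lem:Bound}(c), the renamed subthreads are threads in $y_0$. They have the first property.

For the second, let $h, v_1, \ldots, v_{n_0}$ be consecutive names on one of them, bound on the right, say. Suppose the site $z$ of $v_1$ is in $[D'/3, 2D'/3]$, and some occurrence of $v_1$ is not preceded by $h$. Choose absent names $p_1, \ldots, p_{n_0}$. Apply $(v_1\;p_1)_C$, where $C$ says ``not preceded by $h$''. Then, for $j = 2, \ldots, n_0$, apply $(v_j\;p_j)_C$, where $C$ says ``preceded by $p_{j-1}$''. Afterwards $p_1, \ldots, p_{n_0}$ is a chain, and the $K$ old chains are still chains.

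By Lemmas~\ref{lem:Bound}(a) and~\ref{lem:Local}(c), the region in which changes have occurred starts within $\theta + n_0 R + R$ of $z$ and grows by at most $\rho + R$ per gate. So the locations of $h$, the $v_j$ and the $p_j$ end up at small distance from $z$. By Lemma~\ref{lem:Local}(d), the location of every other name on the old chains stays at small distance from its old site. Hence any threads on the old chains still have subthreads crossing every interval of length $D$ in $[0.3D', 0.7D']$. By $(*)$, the new chain gives a further thread crossing such an interval, again a contradiction.

Passing to subthreads crossing $[D'/3, 2D'/3]$ finishes the proof.
\end{proof}

\section{The proof of the main theorem}

Let $x = \theta + 2R + 2\rho$, and choose a small $n$ large enough for $(*)$ with this $x$. Choose sites $z^0, z^1$ near $D'/2$ whose distance is small, but at least $100(KnR + \theta + \rho)$.

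On each of the $K$ threads of $y_0$, and for each $i \in \{0,1\}$, choose a name whose site is within $R$ of $z^i$. We call it a \emph{centre}. Its \emph{block} consists of the centre and the $2n$ names on either side of it on the thread. The $2K$ blocks are disjoint. Let $M$ be the set of their names.

Read the first thread from left to right as a word of $W$. Interchanging $z^0$ and $z^1$ if necessary, it contains the block at $z^0$, then names $f_1, \ldots, f_k$ with $k \geq 1$, and then the block at $z^1$. Let $f$ be the last name of the first of these blocks, and $f'$ the first name of the second.

A \emph{marking} of a configuration $y$ is a type-preserving injection $\iota$ from $M$ to the names present in $y$ such that:
\begin{enumerate}
\item[(M1)] the images of consecutive names in a block are bound to each other in both directions, on the same sides as in $y_0$;
\item[(M2)] $Z(\iota h, y) = Z(h, y_0)$ for each centre $h$.
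\end{enumerate}
We call the names in $\iota(M)$ \emph{marked}, and usually omit $\iota$ when referring to them. By Lemma~\ref{lem:Bound}(b), the location of a marked name lies within $\theta + (2n+1)R$ of the site $z^i$ of its block. The marking has \emph{spins} $(s,s')$ if $f$ is bound to $s^\ell$ on the right and $f'$ is bound to $(s')^\ell$ on the left.

Identify $(y,\iota)$ with $(\pi y, \pi\iota)$ whenever the renaming $\pi$ fixes all unmarked present names. For each type-preserving injection avoiding those names, a class has exactly one representative with that marking. Let $N(s,s')$ be the number of classes with spins $(s,s')$. We show that the $q \times q$ matrix $N$ is invertible and has rank at most $r^2$, which proves Theorem~\ref{thm:Main}.

\begin{lemma}
\label{lem:Protect}
Let $(y,\iota)$ be marked. Suppose $h = f$, or $h$ is the first term of a chain, bound on the left, that consists of unmarked names followed by $f$. Let $g$ be a gate with anchor $h$ that mentions no other marked name. Then $\iota$ is a marking of $gy$.
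\end{lemma}

\begin{proof}
Suppose $Z(h,y)$ has a site within $x$ of $z^i$. Continue the chain from $h$ through the last $n$ names of the block of $f$. This gives a thread with at least $n$ names starting at that site. Each of the $K$ centres at $z^i$ gives two more threads starting within $x$ of $z^i$, formed by the $n$ names on either side of it.

These $2K+1$ threads are disjoint. By $(*)$, some $K+1$ of them have subthreads crossing the same interval of length $D$, a contradiction.

By Lemma~\ref{lem:Bound}(a), $g$ therefore changes no site within $x - R$ of $z^i$. So it changes no location within $x - R - \rho = \theta + R + \rho$ of $z^i$. By Lemma~\ref{lem:Local}(d), the locations of the centres at $z^i$ remain in this range. This proves (M2). Condition (M1) is preserved because $g$ does not alter any occurrence of a marked name.
\end{proof}

\begin{lemma}
\label{lem:Invertible}
The matrix $N$ is invertible.
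\end{lemma}

\begin{proof}
Let $s \neq s'$ and $t \neq s$. We first show $N(s,s') \leq N(t,s')$.

Take $(y,\iota)$ with spins $(s,s')$, and let $m$ be an integer just above the bound in Lemma~\ref{lem:Support}(c). Put $h_0 = f$ and choose absent names $h_1, \ldots, h_m$ so that the types alternate. Let $\Phi \in G$ apply, in this order,
\begin{itemize}
\item the gates $E(h_{j-1},s,h_j)$ for $j = 1, \ldots, m$;
\item the gates $F(h_j,a,s,t)$ for $1 \leq j \leq m$ and $1 \leq a < \ell$;
\item the gates $E(h_{j-1},t,h_j)$ for $j = m, \ldots, 1$.
\end{itemize}
In any point of $T(y)$, each occurrence of $f$ is followed by a run of the spin $s$. The first stage converts the run into $h_1 h_2 \cdots$, leaving fewer than $\ell$ spins. Indeed, the run has length less than $m\ell$, since otherwise $m$ names would become present. The second stage recolours the remaining spins, and the third converts the names back into spins. So $\Phi$ acts on $T(y)$ by changing each run that follows $f$ from $s$ to $t$.

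At every step, each present $h_j$ with $j \geq 1$ is bound on the left to $h_{j-1}$, and gates with an absent anchor do nothing. By Lemma~\ref{lem:Protect}, $\iota$ is a marking of $\Phi y$. Since $s \neq s'$, none of the recoloured runs ends at an occurrence of $f'$. So the new spins are $(t,s')$, and the set of present names is unchanged.

Different choices of $\iota$ and the $h_j$ differ by a renaming that fixes the unmarked present names. Hence we have defined a map on classes. Two classes with the same image have the same unmarked present names, so we may use the same $\iota$ and $\Phi$ for both. As $\Phi$ is a bijection, the classes coincide. This proves the inequality.

When $t = s'$, the inequality is strict. For no class in the image does a word $f t^a f'$ occur in $T$. On the other hand, apply $E(f_{j-1},t,f_j)$ to $y_0$ for $j = k, \ldots, 1$, where $f_0 = f$. By Lemmas~\ref{lem:Clean} and~\ref{lem:Protect}, the result is marked by the identity on $M$ and has spins $(t,t)$, and $f t^{k\ell} f'$ occurs in its set $T$.

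Thus the off-diagonal entries in column $s'$ of $N$ have a common value $a_{s'} \geq 0$, and the diagonal entry is $a_{s'} + b_{s'}$ with $b_{s'} > 0$. Therefore
\[ \det N = \Big(1 + \sum_s a_s/b_s\Big) \prod_s b_s > 0. \qedhere \]
\end{proof}

\begin{lemma}
\label{lem:Rank}
The matrix $N$ has rank at most $r^2$.
\end{lemma}

\begin{proof}
Cut the circle $\Z/L\Z$ midway between $z^0$ and $z^1$, and at the opposite point. This gives two arcs, each containing one of the $z^i$. The locations of marked names are more than $|M|R + 3\rho$ away from the cuts. By Lemma~\ref{lem:Local}(b), all representatives of a class agree within this distance of the cuts. In particular a class determines the vertices $u, v$ that the path visits at the cuts. Write $N = \sum_{u,v} N_{uv}$ accordingly. It suffices to show that each $N_{uv}$ has rank at most one, that is,
\[ N_{uv}(s,s')\, N_{uv}(t,t') = N_{uv}(s,t')\, N_{uv}(t,s'). \]

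Take a pair of classes counted on the left, with representatives $(y_1,\iota)$ and $(y_2,\iota)$ having the same marking. Let $y_3$ follow $y_1$ on the arc of $z^0$ and $y_2$ on the other arc. Let $y_4$ do the opposite. These are closed paths, since the vertices at the cuts agree.

Let $U$ be the set of names whose location in $y_3$ or $y_4$ comes within $\rho$ of a cut. By Lemma~\ref{lem:Local}(c), $U$ does not depend on $\iota$. So we may require that $\iota$ also avoids $U$. By the same lemma, each marked name then has the same location in $y_3$ as in $y_1$ if its block is at $z^0$, and as in $y_2$ otherwise. By Lemma~\ref{lem:Bound}(c), $\iota$ is a marking of $y_3$ with spins $(s,t')$. Likewise it is a marking of $y_4$ with spins $(t,s')$.

We check that the resulting classes do not depend on $\iota$. It is enough to compare two choices with disjoint images. Let $\pi$ exchange them, as a product of $|M|$ transpositions. An unmarked name present in $y_3$ or $y_4$ lies in $U$ or is an unmarked name of $y_1$ or $y_2$, so $\pi$ fixes it. The radius of $\pi$ is at most $|M|R$. By Lemma~\ref{lem:Local}(b), $\pi$ changes none of the four configurations within this distance of a cut. Thus $\pi y_3$ and $\pi y_4$ are the configurations obtained by gluing $\pi y_1$ and $\pi y_2$.

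Finally, the same construction applied to $(y_3,\iota)$ and $(y_4,\iota)$ returns the original pair. So it is a bijection between the pairs counted on the two sides.
\end{proof}

Lemmas~\ref{lem:Invertible} and~\ref{lem:Rank} give $q \leq r^2$, and Theorem~\ref{thm:Main} is proved.

\medskip

The shift $X_q$ is conjugate to an edge shift with $q+1$ vertices, which record whether the last symbol was free and, if not, which spin it was. So the least number of vertices needed for a faithful action of $G_q$ lies between $\sqrt q$ and $q+1$. The square in our bound comes from cutting the circle twice.

\begin{question}
If $G_q$ embeds in the automorphism group of an irreducible edge shift with $r$ vertices, must $q \leq r$?
\end{question}

Irreducibility was used to close up paths into periodic points, and our argument says nothing without it.

\begin{question}
Is there a reducible SFT whose automorphism group contains all the groups $G_q$?
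\end{question}

\end{document}
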